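\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\newcommand\pn[1]{{\mathbb P}^{#1}}
\newcommand\zed{{\mathbb Z}}
\newcommand\rat{{\mathbb Q}}
\newcommand\comp{{\mathbb C}}
\newcommand\cO{{\mathcal O}}
\DeclareMathOperator{\codeg}{codeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}

\title[Polarized varieties of high codegree]{Covering polarized varieties of high codegree\\ by rational curves of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L$ be an ample and spanned line bundle on an $n$-dimensional klt
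variety $X$ which is of Fano type or has Picard number one. We show that if
$K_X+(n-d)L$ has no sections and $n\ge 4d-1$, then $X$ is covered by lines.
This extends the Cayley theorem for lattice polytopes beyond toric
varieties. The toric constant $2$ has to be replaced by $4$, and we prove that
$4$ is optimal. We also find the optimal constant for rational curves of any
given degree, and give a version for all varieties with rational
singularities.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

By a \emph{polarized variety} we mean a pair $(X,L)$, where $X$ is a complex
projective variety of dimension $n\ge2$ with rational singularities, and $L$
is an ample and spanned line bundle on $X$. We write $\omega_X=\cO_X(K_X)$.
The degree of a curve $R\subset X$ is $L\cdot R$, and a \emph{line} is a
rational curve of degree one. We say that $X$ is \emph{covered} by curves of a
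given kind if every point of $X$ lies on such a curve.

\begin{definition}
The \emph{codegree} and the \emph{degree} of $(X,L)$ are
\begin{align*}
\codeg(X,L)&:=\min\{t\in\zed_{\ge1}\mid H^0(X,\omega_X\otimes L^t)\neq0\},\\
\deg(X,L)&:=n+1-\codeg(X,L).
\end{align*}
\end{definition}

The degree lies between $0$ and $n$. It should not be confused with the
number $L^n$.

\begin{definition}
The \emph{vanishing index} of $(X,L)$ is
\[
\rho(X,L):=\min\{r\in\zed_{\ge0}\mid H^i(X,L^t)=0\text{ for all } i>0,\ t\ge r\}.
\]
\end{definition}

\begin{example}
A lattice polytope $P$ defines a polarized toric variety $(X,L)$ with
$\rho(X,L)=0$. The sections of $\omega_X\otimes L^t$ have a basis indexed by
the interior lattice points of $tP$. Hence $\deg(X,L)$ is the degree of $P$
in the sense of \cite{BN}. By \cite{Ito}, $P$ is a Cayley polytope exactly
when $X$ is covered by lines.
\end{example}

\begin{rem}\label{KV}
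If $(X,\Delta)$ is klt and $rL-(K_X+\Delta)$ is nef and big for an integer
$r\ge0$, then $\rho(X,L)\le r$ by Kawamata--Viehweg vanishing \cite{KM}. So
$\rho=0$ on every variety of Fano type, and $\rho\le1$ on every variety
underlying a klt Calabi--Yau pair.
\end{rem}

Batyrev and Nill \cite{BN} asked whether lattice polytopes of fixed degree and
large dimension are Cayley polytopes. Stated in terms of lines, their question
makes sense without a torus action.
\medskip

\noindent{\sc Question}. \emph{Is there an integer $N(d)$ such that every
polarized variety of degree at most $d$ and dimension at least $N(d)$ is
covered by lines? How small can $N(d)$ be?}
\smallskip

For toric varieties, Haase, Nill and Payne \cite{HNP} found a quadratic bound.
Dickenstein, Di Rocco and Piene \cite{DDP} brought adjunction theory to the
problem, and obtained the bound $2d+1$ for smooth $\rat$-normal polytopes.
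Dickenstein and Nill \cite{DN} removed the $\rat$-normality, and Hofscheier and
Kurylenko \cite{HK} recently proved this bound for all lattice polytopes.
Outside the toric setting, the closest earlier results concern $d\le 1$, where
H\"oring \cite{Ho} showed that $K_X+(n-1)L$ is not nef on a polarized manifold
of such degree. Numerical criteria of a different kind for being covered by
lines are given in \cite{KNS}.
\medskip

\noindent{\sc Answer}. For varieties of Fano type, and for klt varieties of
Picard number one, $N(d)=4d-1$ works. For varieties of Fano type the best
possible value is $4d-o(d)$. In particular, the toric bound $2d+1$ does not
extend.
\medskip

The answer is the case $e=1$ of the following theorem.

\begin{theorem}\label{main}
Let $e\ge1$ be an integer.
\begin{enumerate}
\item[{\rm(1)}] A polarized variety of dimension $n$, degree $d$ and
vanishing index $\rho$ is covered by rational curves of degree at most $e$ if
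\[
d\Bigl(1+\frac{\rho}{n}\Bigr)\le\frac{e}{2(e+1)}\,(n+1).
\]
\item[{\rm(2)}] If $X$ is klt and $K_X$ is numerically proportional to $L$,
then the same conclusion holds whenever $d\le\frac{e}{2(e+1)}(n+1)$.
\item[{\rm(3)}] There is a constant $c_e$ such that for all large $n$ there
is an $n$-dimensional polarized klt Fano variety, with $K_X$ numerically
proportional to $L$ and
\[
d\le\frac{e}{2(e+1)}\,n+c_e\,n^{2/3}(\log n)^{1/3},
\]
which is not covered by rational curves of degree at most $e$.
\end{enumerate}
\end{theorem}

In \cite{DDP} it is conjectured that a codegree of about $\frac{n+1}{s}$
should force a generalized Cayley structure of order $s$. Part (3) shows that
nothing of this kind holds for general varieties: a codegree above
$\frac{n+1}2$ does not give covering rational curves of bounded degree.

We expect that the factor $1+\frac\rho n$ can be omitted in (1). We do not
prove this, so the theorem leaves the Question unanswered when the vanishing
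index is unbounded and (2) does not apply. Example~\ref{scroll} shows where our
method stops.

The proof of (1) and (2) combines two known tools, the decomposition theorem of
Eisenbud and Schreyer \cite{ES} and the optimal form of bend-and-break due to
Jovinelly, Lehmann and Riedl \cite{JLR}. In Section~\ref{sec:slope} we use the
former to bound $K_X\cdot L^{n-1}$ in terms of the codegree.
Section~\ref{sec:covers} constructs the examples as abelian covers of
projective space. Section~\ref{sec:proof} contains the proof of
Theorem~\ref{main} and some consequences.

\section{The codegree and the canonical class}\label{sec:slope}

Let $(X,L)$ be a polarized variety of dimension $n$, degree $d$ and vanishing
index $\rho$.

\begin{definition}
The \emph{slope} of $(X,L)$ is the rational number
\[
\sigma=\sigma(X,L):=\frac{-K_X\cdot L^{n-1}}{L^n}.
\]
\end{definition}

Recall from \cite{ES} that a vector bundle $E$ on $\pn n$ is
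\emph{supernatural} with integer roots $z_1>\dots>z_n$ if
\[
\chi(E(t))=\frac{\rk E}{n!}\prod_{j=1}^n(t-z_j),
\]
and each twist $E(t)$ has at most one nonzero cohomology group. This group is
$H^0$ for $t>z_1$, it is $H^j$ for $z_j>t>z_{j+1}$, and it is $H^n$ for
$t<z_n$. For instance, $\omega_{\pn n}$ is supernatural with roots
$n,\dots,1$.

\begin{theorem}[{\cite[Thm.~0.5]{ES}}]\label{ESthm}
For every vector bundle $F$ on $\pn n$ there are finitely many supernatural
bundles $E_\alpha$ and positive rational numbers $c_\alpha$ such that
$h^i(F(t))=\sum_\alpha c_\alpha\, h^i(E_\alpha(t))$ for all $i$ and $t$.
\end{theorem}

\begin{proposition}\label{slope}
Every polarized variety satisfies
\[
\sigma\ \ge\ n+1-2d\Bigl(1+\frac\rho n\Bigr)\Bigl(1-\frac1{L^n}\Bigr).
\]
\end{proposition}

\begin{proof}
A general choice of $n+1$ sections of $L$ defines a finite morphism
$\pi\colon X\to\pn n$ of degree $L^n$ with $\pi^*\cO(1)=L$. Since $X$ is
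Cohen--Macaulay, $\pi_*\cO_X$ is a vector bundle, and the trace map splits off
$\cO_{\pn n}$ from it. Duality gives
\[
\pi_*\omega_X=(\pi_*\cO_X)^\vee\otimes\omega_{\pn n}=\omega_{\pn n}\oplus F,
\]
where $F$ is a vector bundle of rank $L^n-1$.

Let $w_1>\dots>w_n$ be the integers
\[
n-d,\ n-d-1,\ \dots,\ 1,\qquad -\rho,\ -\rho-1,\ \dots,\ -\rho-d+1 .
\]
We claim that
\begin{equation}\label{van}
H^i(X,\omega_X\otimes L^{w_j})=0\qquad\text{for all $i<n$ and all $j$.}
\end{equation}
For $1\le w_j\le n-d$, the case $i=0$ is the definition of $d$, and the case
$i>0$ is Kodaira vanishing, which holds for rational singularities. For
$w_j\le-\rho$, the group is Serre dual to $H^{n-i}(X,L^{-w_j})$, which
vanishes by the definition of $\rho$.

Apply Theorem~\ref{ESthm} to $F$, and let $z_1>\dots>z_n$ be the roots of one
of the bundles $E_\alpha$. Because the coefficients $c_\alpha$ are positive,
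\eqref{van} gives $H^i(E_\alpha(w_j))=0$ for all $i<n$. Hence each $w_j$ is
either a root of $E_\alpha$ or is smaller than $z_n$.

It follows that $z_j\ge w_j$ for all $j$. This is clear if $w_j<z_n$.
Otherwise $w_1,\dots,w_j$ are $j$ distinct roots, all of them at least $w_j$.
Summing over $j$, we get
\begin{equation}\label{roots}
\sum_{j=1}^n z_j\ \ge\ \sum_{j=1}^n w_j\ =\ \frac{n(n+1)}2-d(n+\rho).
\end{equation}

Riemann--Roch on a resolution of $X$ gives
\[
\chi(\omega_X\otimes L^t)=\frac{L^n}{n!}\Bigl(t^n-\frac{n\sigma}2\,t^{n-1}+\cdots\Bigr).
\]
This polynomial equals
$\chi(\omega_{\pn n}(t))+\sum_\alpha c_\alpha\chi(E_\alpha(t))$. The
coefficients of $t^n$ give $\sum_\alpha c_\alpha\rk E_\alpha=L^n-1$. The
coefficients of $t^{n-1}$, together with \eqref{roots}, give
\[
L^n\cdot\frac{n\sigma}2\ \ge\ \frac{n(n+1)}2+(L^n-1)\Bigl(\frac{n(n+1)}2-d(n+\rho)\Bigr),
\]
which is the desired inequality.
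\end{proof}

\begin{example}
Equality holds for $(\pn2,\cO(2))$, where $d=1$, $\rho=0$, $L^2=4$ and
$\sigma=\frac32$. It also holds for a smooth quadric hypersurface, where
$d=1$, $\rho=0$, $L^n=2$ and $\sigma=n$.
\end{example}

If $K_X$ is proportional to $L$, then the slope in turn bounds the vanishing
index. This lets us eliminate $\rho$.

\begin{corollary}\label{fano}
Assume that $X$ is klt, that $K_X$ is numerically proportional to $L$, and that
$2d\le n$. Then $-K_X$ is ample and $\rho=0$.
\end{corollary}

\begin{proof}
We have $K_X\equiv-\sigma L$, so by Remark~\ref{KV} it suffices to show that
$\sigma>0$. For $d=0$ this follows from Proposition~\ref{slope}. Suppose that
$d\ge1$ and $\sigma\le0$. By Remark~\ref{KV},
$\rho\le\lfloor-\sigma\rfloor+1\le1-\sigma$. Proposition~\ref{slope} then gives
\[
n+1-\sigma\ <\ \frac{2d}n\,(n+\rho)\ \le\ n+\rho\ \le\ n+1-\sigma,
\]
a contradiction.
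\end{proof}

\begin{example}\label{scroll}
In general $\sigma$ is not bounded below in terms of $n$ and $d$. Let
$B\subset\pn n$ be a smooth nondegenerate curve of degree $\delta$ and genus
$g$. Let $X\subset B\times(\pn n)^\vee$ consist of the pairs $(b,H)$ with
$b\in H$, and let $L$ be the pullback of $\cO(1)$ by the finite morphism
$X\to(\pn n)^\vee$. Then $X$ is a linear $\pn{n-1}$-bundle over $B$, so
$d\le1$.

We have $L^n=\delta$, and the preimage of a general line is isomorphic to $B$.
Adjunction gives $\sigma=n-1-\frac{2g-2}\delta$, which tends to $-\infty$ when
$B$ is a complete intersection of growing degrees. These varieties are covered
by lines, but the slope does not detect it.
\end{example}

\section{Abelian covers of projective space}\label{sec:covers}

Linear codes were used to study lattice simplices of small degree by Batyrev
and Hofscheier \cite{BH}. Higashitani \cite{Hi} used binary simplex codes to
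produce simplices with few Cayley factors. Our examples follow this idea: they
are general linear sections of the toric varieties of such simplices.

Fix integers $q\ge2$ and $N>n$. Let $G\subset(\zed/q)^N$ be a subgroup whose
elements have coordinate sum zero. We represent coordinates by integers
$0\le g_i<q$, and set
\[
h(g):=\frac1q\sum_{i=1}^N g_i,\qquad h(G):=\max_{g\in G}h(g).
\]
Thus $h(g)$ is an integer for $g\in G$. Let $G^\perp$ be the orthogonal of $G$
for the standard pairing. Let $w(G)$ be the least number of nonzero coordinates
of a nonzero element of $G^\perp$.

Let $\Lambda\cong\pn n$ be a general linear subspace of $\pn{N-1}$ through the
point $o=(1:\dots:1)$. The coordinate hyperplanes $H_i=(x_i=0)$ cut out a
simple normal crossing divisor on $\Lambda$.

\begin{definition}
We denote by $\pi\colon X_G\to\Lambda$ the normalization of $\Lambda$ in the
field generated over $\comp(\Lambda)$ by the functions
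\[
y_g:=\prod_{i=1}^N(x_i/x_1)^{g_i/q},\qquad g\in G,
\]
and we set $L_G:=\pi^*\cO_\Lambda(1)$.
\end{definition}

\begin{lemma}\label{invariants}
Assume $h(G)\le n$ and $w(G)\ge2$. Then $(X_G,L_G)$ is a klt polarized variety
of degree $h(G)$ and vanishing index $0$, and
\[
K_{X_G}\equiv\Bigl(\frac{q-1}q\,N-n-1\Bigr)L_G.
\]
\end{lemma}

\begin{proof}
The morphism $\pi$ is an abelian cover branched along a simple normal crossing
divisor. So $X_G$ has quotient singularities, and the eigensheaf decomposition
reads $\pi_*\cO_{X_G}=\bigoplus_{g\in G}\cO(-h(g))$; see \cite[\S3]{EV} and
\cite{Pa}. Since $h(G)\le n$, the vanishing index is $0$. By duality,
$\pi_*\omega_{X_G}=\bigoplus_{g\in G}\cO(h(g)-n-1)$, so the codegree is
$n+1-h(G)$.

Since $w(G)\ge2$, each coordinate projection $G\to\zed/q$ is surjective. Hence
the ramification index over each $H_i$ is $q$, and the last formula is the
Hurwitz formula.
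\end{proof}

\begin{proposition}\label{nocurves}
Set $e=q-1$, and assume $\lfloor eN/w(G)\rfloor\le N-n$. Then no rational curve
of degree at most $e$ on $X_G$ meets $\pi^{-1}(o)$.
\end{proposition}

\begin{proof}
Let $\Phi$ be the set of maps
$\varphi=(\varphi_1:\dots:\varphi_N)\colon\pn1\to\pn{N-1}$ such that
\begin{itemize}
\item[(i)] the $\varphi_i\in\comp[t]$ are monic of a common degree $\delta$,
with $1\le\delta\le e$, and have no common zero,
\item[(ii)] the product $\varphi_1\cdots\varphi_N$ has at most $N-n$ distinct
zeros.
\end{itemize}
This set does not depend on $\Lambda$. We first show that $\Lambda$ contains no
curve $\varphi(\pn1)$ with $\varphi\in\Phi$.

By (i), the product has at least two distinct zeros. An affine change of the
variable $t$ moves two of them to $0$ and $1$, and preserves the image of
$\varphi$. The zeros determine $\varphi$ up to finitely many choices. So the
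images of the maps in $\Phi$ form finitely many families of dimension at most
$N-n-2$.

Each image contains $o=\varphi(\infty)$, and hence meets $H_1$ in a nonempty
finite set. All these finite sets lie in one closed subset
$Z\subset H_1\cong\pn{N-2}$ of dimension at most $N-n-2$. Since
$\Lambda\cap H_1$ is a general linear subspace of $H_1$ of dimension $n-1$, it
misses $Z$. This proves the claim.

Now let $f\colon\pn1\to X_G$ be the normalization of a rational curve of degree
$\delta\le e$, with $\pi(f(\infty))=o$. Then $\varphi:=\pi\circ f$ can be
written as in (i). For $p\in\comp$, set $u(p):=(\ord_p\varphi_i)_{i}$.

For $g\in G$, the function $\prod_i(\varphi_i/\varphi_1)^{g_i}$ is the $q$th
power of $f^*y_g$. Since $\sum g_i\equiv0 \pmod q$, it follows that $u(p)$
reduces modulo $q$ to an element of $G^\perp$. The entries of $u(p)$ lie
between $0$ and $\delta<q$. So either $u(p)=0$, or at least $w(G)$ of its
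entries are nonzero.

The entries of all the vectors $u(p)$ add up to $\delta N$. Therefore
$\varphi_1\cdots\varphi_N$ has at most $\lfloor eN/w(G)\rfloor\le N-n$ distinct
zeros. Thus $\varphi\in\Phi$, although its image lies in $\Lambda$. This is a
contradiction.
\end{proof}

\begin{example}\label{five}
Let $q=2$, $N=7$ and $n=5$, and let $G$ be the binary simplex code. Its nonzero
words have weight $4$, and $G^\perp$ is the Hamming code. So $h(G)=2$ and
$w(G)=3$. We obtain a Fano variety of degree $d=2$ and dimension $2d+1$ which
is not covered by lines.
\end{example}

It remains to find groups with $h(G)$ small and $w(G)$ large.

\begin{lemma}\label{codes}
Let $2\le w\le N$, and set $r=\lceil w\log_2(qN)\rceil+2$. There is a group $G$
as above with
\[
w(G)\ge w\qquad\text{and}\qquad h(G)\le\frac{q-1}{2q}\,N+\sqrt{Nr\log q}.
\]
\end{lemma}

\begin{proof}
Choose $a_1,\dots,a_N\in(\zed/q)^r$ uniformly and independently. Let $G'$ be
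the group of all vectors $g(y):=(\langle y,a_i\rangle)_i$ with
$y\in(\zed/q)^r$. Let $G\subset G'$ be the subgroup of vectors with coordinate
sum zero. Then $G^\perp=G'^\perp+\zed\mathbf 1$, where
$\mathbf 1=(1,\dots,1)$.

A given nonzero vector $v$ lies in $G'^\perp$ exactly when $\sum v_ia_i=0$, and
this has probability at most $2^{-r}$. Consider the vectors
$u+\lambda\mathbf 1$, where $u\ne0$ has fewer than $w$ nonzero coordinates.
They are all nonzero, and there are at most $(qN)^w$ of them. Hence $w(G)<w$
with probability at most $\frac14$.

For fixed $y$, the coordinates of $g(y)$ are independent and uniformly
distributed on a subgroup of $\zed/q$, of order $q'$ say. So $h(g(y))$ is a sum
of $N$ independent variables with values in $[0,1]$ and mean
$\frac{q'-1}{2q'}\le\frac{q-1}{2q}$. By Hoeffding's inequality, it exceeds the
stated bound with probability at most $\exp(-2r\log q)=q^{-2r}$. There are
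$q^r$ choices of $y$, so the bound on $h(G)$ fails with probability at most
$q^{-r}\le\frac14$.
\end{proof}

\section{Rational curves on varieties with high codegree}\label{sec:proof}

We use bend-and-break in the following form. The classical bound of Miyaoka and
Mori has $2n$ in place of $n+1$, and would not produce lines here.

\begin{theorem}[{\cite[Thm.~1.1]{JLR}}]\label{BB}
Let $X$ be a projective variety of dimension $n$, and let $H$ be a nef divisor
on $X$. Let $C$ be an irreducible curve in the smooth locus of $X$ with
$K_X\cdot C<0$. Then every point of $C$ lies on a rational curve $R$ with
\[
H\cdot R\le(n+1)\,\frac{H\cdot C}{-K_X\cdot C}.
\]
\end{theorem}

\begin{lemma}\label{cover}
If $\sigma(X,L)>\frac{n+1}{e+1}$, then $X$ is covered by rational curves of
degree at most $e$.
\end{lemma}

\begin{proof}
Let $C$ be the intersection of $n-1$ general members of $|L|$. Since $X$ is
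normal and $L$ is ample and spanned, $C$ is an irreducible curve in the smooth
locus of $X$. We have $-K_X\cdot C=\sigma\,L\cdot C$. By Theorem~\ref{BB},
each point of $C$ lies on a rational curve of degree at most
$(n+1)/\sigma<e+1$.

The curves $C$ sweep out a dense subset of $X$. The union of all rational
curves of degree at most $e$ is closed, because these curves form a bounded
family and can only degenerate to unions of such curves. So this union is $X$.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{main}.}
(1) If $d=0$, Proposition~\ref{slope} gives $\sigma\ge n+1$. If $d\ge1$, it
gives
\[
\sigma\ >\ n+1-2d\Bigl(1+\frac\rho n\Bigr)\ \ge\ n+1-\frac{e(n+1)}{e+1}\ =\ \frac{n+1}{e+1}.
\]
In both cases Lemma~\ref{cover} applies.

(2) The hypothesis implies $2d<n+1$, that is, $2d\le n$. By
Corollary~\ref{fano} we have $\rho=0$, and (1) applies.

(3) Set
\[
q=e+1,\qquad w=\lceil(n/\log n)^{1/3}\rceil,\qquad N=n+\lceil2en/w\rceil.
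\]
For large $n$ we have $2\le w\le N\le2n$. The group $G$ of Lemma~\ref{codes}
then satisfies $eN/w(G)\le 2en/w\le N-n$. Moreover,
\begin{align*}
h(G)&\le\frac{e}{2(e+1)}\,n+O\Bigl(\frac nw+\sqrt{nw\log n}\Bigr)\\
&=\frac{e}{2(e+1)}\,n+O\bigl(n^{2/3}(\log n)^{1/3}\bigr),
\end{align*}
where the implied constants depend only on $e$.

For large $n$ we also have $h(G)\le n$ and $\frac{q-1}qN<n+1$. By
Lemma~\ref{invariants}, $(X_G,L_G)$ is a klt Fano variety of degree $h(G)$
whose canonical class is proportional to $L_G$. By Proposition~\ref{nocurves},
it is not covered by rational curves of degree at most $e$.
\hfill$\square$
\medskip

Taking $e=1$ gives the Answer stated in the Introduction, in the following
quantitative form.

\begin{corollary}
Let $N(d)$ be the least integer such that every polarized variety of Fano type,
of degree at most $d$ and dimension at least $N(d)$, is covered by lines. Then,
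for $d\ge2$,
\[
4d-O\bigl(d^{2/3}(\log d)^{1/3}\bigr)\ \le\ N(d)\ \le\ 4d-1.
\]
\end{corollary}

Corollary~\ref{fano} can also be read as an effective non-vanishing theorem. It
does not require $K_X$ to be Cartier.

\begin{corollary}
Let $(X,L)$ be a klt polarized variety with $K_X\equiv aL$ and $a\ge0$. Then
$H^0(X,\omega_X\otimes L^t)\neq0$ for all $t\ge\lfloor\frac{n+1}2\rfloor$. This
bound is optimal up to $O(\sqrt{n\log n})$, already for $a=0$.
\end{corollary}

\begin{proof}
By Corollary~\ref{fano} we have $2d\ge n+1$, so $\codeg(X,L)\le\frac{n+1}2$.
Since $L$ is spanned, the non-vanishing persists for larger $t$.

For the second statement, apply Lemma~\ref{codes} with $q=w=2$ and $N=2n+2$.
For large $n$, Lemma~\ref{invariants} gives $K_{X_G}\equiv0$ and
$\codeg(X_G,L_G)\ge\frac{n+1}2-O(\sqrt{n\log n})$.
\end{proof}

We end with two open points. The first is the removal of $\rho$ from
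Theorem~\ref{main}\,(1). By Example~\ref{scroll}, this requires testing $K_X$
against curves other than linear sections.

The second is to understand when the toric constant $2$ survives. It does when
$\omega_X\cong L^{-c}$ with $c\ge1$, since then $\sigma=c=n+1-d$, and
Lemma~\ref{cover} gives lines for $n\ge2d$. In Example~\ref{five}, on the other
hand, $|L_G|$ defines a cover of degree $8$, and the examples of
Section~\ref{sec:covers} are all built as covers. It would be interesting to
know whether $n\ge2d+1$ suffices for a projectively normal variety of Fano type.

\end{document}
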